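\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,url}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{cor*}{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter\let\c@equation\c@thm\makeatother
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fj}{\mathfrak{j}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
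\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}
\title{Finite spectra of type $n$ are exponentially large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the total rank problem for finite spectra. For every prime $p\ge5$ and every $n$, we show that a nonzero finite $p$-local spectrum of type at least $n$ has nonzero mod $p$ homology in at least $2^n$ degrees. Thus the least number of cells in a complex of type $n$ is $2^n$, and we prove that only generalized Moore spectra attain it. The corresponding bound for differential graded modules is known to be false.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\paragraph{\bf Motivation and background}
A finite $p$-local spectrum has type at least $n$ if it is acyclic for the Morava $K$-theories $K(0),\dots,K(n-1)$. Mitchell \cite{Mit} showed that every type occurs, and the periodicity theorem of Hopkins and Smith \cite{HS} supplies economical examples. Starting from the sphere, one cones off a power of $p$, then a power of $v_1$, and so on up to $v_{n-1}$. The resulting generalized Moore spectrum has type $n$ and $2^n$ cells. Much effort has gone into lowering the exponents in this construction, most recently in work on Smith--Toda complexes \cite{OAI,Ang26}, but the number of cells remains $2^n$. Can a complex of type $n$ be built from fewer?

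This is the chromatic case of the total rank problem, which asks whether a nonzero finite free complex with support of codimension $n$ must be as large as a Koszul complex. Forms of the problem were raised by Buchsbaum--Eisenbud \cite{BE} and Horrocks for resolutions, by Carlsson \cite{Car} for free actions of elementary abelian groups, and by Halperin \cite{Hal} for torus actions. Walker \cite{Wal} proved the bound $2^n$ for resolutions over regular local rings of residue characteristic different from $2$. For general differential modules there are linear bounds \cite{ABI}, but Iyengar and Walker \cite{IW} showed that the bound $2^n$ fails in odd characteristic once $n\ge8$. After substituting suitable powers of the $v_i$ for the variables, their examples become graded differential modules over $\F_p[v_1,\dots,v_n]$. The chromatic question therefore cannot be decided by the module structure and the grading alone.

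One topological case is classical. If the Margolis homology of $H^*(X;\F_p)$ vanishes for $Q_0,\dots,Q_{n-1}$, then $H^*(X;\F_p)$ is free over the exterior algebra on these operations, by the criterion of Adams and Margolis \cite{AM}. The dimension is then divisible by $2^n$. This hypothesis already fails for $S^0/p^2$. We regard the general question as folklore, and we know of no earlier lower bound that is better than linear in $n$.

Our main result answers it at all primes other than $2$ and $3$.

\begin{thm*}
Let $p\ge5$, and let $X$ be a nonzero finite $p$-local spectrum of type at least $n$. Then $H_i(X;\F_p)\ne0$ for at least $2^n$ values of $i$. In particular, the least number of cells of a finite $p$-local spectrum of type $n$ is $2^n$.
\end{thm*}

At $p=3$ we obtain the weaker bound $(3/2)^n$. We prove nothing at $p=2$.\\

\paragraph{\bf In more detail.}
We take the large-prime viewpoint, and the setting for a limiting form of our argument, from the work of Barthel, Schlank, and Stapleton \cite{BSS}. They study chromatic homotopy theory in an ultraproduct over all primes, where the growing sparseness of complex oriented theories makes the topology algebraic. Their protoproduct retains families of complexes with a bounded number of cells, while the dimensions of the cells range over an ultrapower $\Z^{\cF}$ of the integers.

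The total rank problem is well suited to this setting, because a counterexample has fewer than $2^n$ cells whatever the prime. Moreover, in $\Z^{\cF}$ the degree of $v_{m+1}$ is infinitely larger than that of $v_m$. We show that this separation of degrees forces a separation of cells. In the limit, the cells of a complex of type at least $n$ fall into two or more clusters, whose widths are infinitesimal compared to the distances between them, and each cluster is a complex of type at least $n-1$. Induction on $n$ then produces $2^n$ cells, and {\L}o\'s's theorem carries the conclusion to almost all primes.

The argument also works at a fixed prime. An algebraic model is needed for only two heights at a time, and for those it exists at every odd prime by work of Franke and Patchkoria \cite{Fra,Pat}. The infinite separation of scales can be replaced by a count of gaps, which succeeds as soon as $p\ge5$. The final argument is thus free of ultrafilters and uniform in $n$. We give the limiting argument first, since it is simpler.\\

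\paragraph{\bf Applications}
The method constrains the Morava $K$-theories of every finite spectrum, whatever its type. Write $w_m(X)$ for the dimension of $K(m)_*X$ over $K(m)_*$.

\begin{thm*}
If $p\ge5$ and $X$ is a nonzero finite $p$-local spectrum, then
\[
\sum_{m\ge0}\frac{w_m(X)}{2^{m+1}}\ge1.
\]
\end{thm*}

Equality holds for the sphere and for all generalized Moore spectra. We also determine the complexes of minimal size. The answer parallels the equality case of Walker's theorem.

\begin{cor*}
Let $p\ge5$. A nonzero finite $p$-local spectrum $X$ of type at least $n$ can be built from $2^n$ cells if and only if $BP_*X$ is a shift of the quotient of $BP_*$ by a homogeneous regular sequence of length $n$.
\end{cor*}

Finally, the main theorem yields a Whitehead theorem for Morava $K$-theory in which the required height is logarithmic in the number of cells and independent of their dimensions.\\

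\paragraph{\bf Outline of the results and proof}
The width of a finite spectrum is the distance between its top and bottom cells. Cutting the skeletal filtration at some of the gaps between cells breaks the spectrum into pieces. Everything above follows from one inequality.

\begin{thm*}
Let $p$ be odd and $J\ge1$. Let $X$ be a nonzero finite $p$-local spectrum of width $D$, and cut $X$ into pieces $X_1,\dots,X_Q$ at gaps of length at least $D/p^J$. Then, for all $m\ge0$,
\[
w_m(X_1)+\dots+w_m(X_Q)\le w_{m+J}(X).
\]
\end{thm*}

When no cuts are made, this is Ravenel's inequality \cite{Rav84}. To prove it, we consider the theory with coefficients $\F_p[v_m,v_k]$, where $k=m+J$. Its algebraic model assigns to $X$ a square-zero matrix of polynomials on the $(v_m,v_k)$-plane, and the restrictions of this matrix to the two axes govern $K(m)_*X$ and $K(k)_*X$.

Cramer's rule and the grading bound the elementary divisors of the matrix along a generic line through the origin, in terms of its rank along the $v_k$-axis. A change of coordinates on the formal group moves the generic line to the $v_m$-axis. This step is unavailable for arbitrary modules. It is a connective version of the comparison between $B(m)$ and $K(m)$ due to Morava and Johnson--Wilson \cite{JW}. We conclude that many differentials in the Atiyah--Hirzebruch spectral sequence for $K(m)_*X$ are too short to cross a cut.\\

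\paragraph{\bf Conventions}
The following notation is in force throughout.
\begin{itemize}
\item The prime $p$ is odd, $q=2p-2$, and all spectra, including $MU$, are $p$-local.
\item We set $K(0)=H\Q$, $v_0=p$, and $I_n=(v_0,\dots,v_{n-1})\subset BP_*$, using Araki's generators.
\item For a finite spectrum $X$, we write $c(X)=\dim H_*(X;\F_p)$, and $X^\vee$ for the Spanier--Whitehead dual.
\item Gradings are homological, and $|x|$ is the degree of $x$.
\end{itemize}

\section{Recollections}

\subsection{Cells and gaps}\label{ss:cells}
A finite spectrum $X$ admits a cell structure with one $d$-cell for each element of a basis of $H_d(X;\F_p)$. We always use such a structure, so that $c(X)$ is both the number of cells and the least possible number.

\begin{defn}
Let $X\ne0$, and let $d_0<\dots<d_s$ be the dimensions of its cells. The \emph{width} of $X$ is $D=d_s-d_0$. The \emph{gaps} of $X$ are the $s$ intervals $(d_{i-1},d_i)$, of lengths $d_i-d_{i-1}$. A choice of $Q-1$ gaps determines a filtration of $X$ by skeleta. Its subquotients $X_1,\dots,X_Q$ are the \emph{pieces} obtained by \emph{cutting} at these gaps.
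\end{defn}

The pieces are nonzero, and the degrees in which they have mod $p$ homology partition $\{d_0,\dots,d_s\}$.

The Atiyah--Hirzebruch spectral sequence shows that $w_m(X)\le c(X)$. For $m\ge1$ its differentials have length at least $2p^m-1$, so
\begin{equation}\label{eq:collapse}
w_m(X)=c(X)\qquad\text{if }D\le 2p^m-2.
\end{equation}
Ravenel's inequality \cite[Theorem 2.11]{Rav84} states that $w_m(X)\le w_{m+1}(X)$ for all $m\geq0$.

\subsection{Regular quotients}
Let $R$ be an $\bE_\infty$-ring whose homotopy is an integral domain concentrated in even degrees. Given a regular sequence $\xi=(\xi_1,\xi_2,\dots)$ of homogeneous elements, let $R/\xi$ be the colimit of the finite smash products over $R$ of the cofibers $R/\xi_i$. Its homotopy is $R_*/(\xi)$. The next lemma is standard; compare \cite{Str}.

\begin{lem}\label{lem:null}
\begin{enumerate}
\item Every homogeneous element of the ideal $(\xi)$ acts on $R/\xi$ by a null map of $R$-modules.
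\item If each $\xi_i$ acts by a null map on an $R$-module $N$, then every class in $\pi_jN$ is the image of $1$ under an $R$-module map $\Sigma^jR/\xi\to N$.
\end{enumerate}
\end{lem}
\begin{proof}
Multiplication by $\xi_i$ on $R/\xi_i$ vanishes on the bottom cell. It therefore factors through an element of $\pi_{2|\xi_i|+1}(R/\xi_i)=0$. Since $R/\xi_i$ is a smash factor of $R/\xi$, and the elements that act trivially form an ideal, (1) follows.

For (2), a map $f\colon\Sigma^jR/(\xi_1,\dots,\xi_{i-1})\to N$ extends over the next cofiber because $\xi_if=0$. A compatible sequence of extensions gives a map from the colimit.
\end{proof}

Write $MU_*=\Z_{(p)}[a_1,a_2,\dots]$ with $|a_i|=2i$. We choose the generators so that the map $MU_*\to BP_*$ classifying the universal $p$-typical law sends $a_{p^j-1}$ to $v_j$ and the other $a_i$ to zero. We also denote $a_{p^j-1}$ by $v_j$. For $m\ge1$, we have
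\[
k(m)=MU/(p,\ a_i: i\ne p^m-1)\qquad\text{and}\qquad K(m)=k(m)[v_m^{-1}].
\]
By a theorem of Angeltveit \cite{Ang08}, every regular quotient of $MU$ admits the structure of an $\bE_1$-algebra over $MU$.

\subsection{Franke's algebraic models}
For a graded ring $A_*$, let $\cD(A_*)$ be the derived category of differential graded modules over $A_*$, viewed as having zero differential. The following effective form of algebraicity was proposed by Franke \cite{Fra} and proved by Patchkoria \cite{Pat}. See \cite{PP} for a general version.

\begin{thm}[Franke, Patchkoria]\label{thm:franke}
Let $A$ be an $\bE_1$-ring such that $A_*$ has graded global dimension $2$ and is concentrated in degrees divisible by an integer that is at least $4$. Then there is an equivalence $\Phi$ from the homotopy category of $A$-modules to $\cD(A_*)$, together with a natural isomorphism of graded $A_*$-modules $H_*\Phi\cong\pi_*$.
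\end{thm}

We will not need $\Phi$ to be triangulated.

\section{Algebraicity for two heights}

In this section we compare $k(m)_*X$ with $K(k)_*X$. The outcome is Proposition~\ref{prop:short}, which says that cancellation at height $k$ forces short differentials at height $m$.

Fix integers $1\le m<k$ and a nonzero finite spectrum $X$. Set $x=v_m$ and $y=v_k$, and choose an $\bE_1$-$MU$-algebra structure on
\[
A=MU/(p,\ a_i:i\ne p^m-1,\,p^k-1).
\]
Then $A_*=\F_p[x,y]$ has global dimension $2$ and is concentrated in degrees divisible by $q\ge4$, so Theorem~\ref{thm:franke} applies.

\subsection{The algebraic model}
We call an $A$-module \emph{sparse} if its homotopy is concentrated in degrees divisible by $q$. Examples are $A/y=k(m)$, $(A/x)[y^{-1}]=K(k)$, and $A/(x,y)=H\F_p$.

\begin{prop}\label{prop:model}
There is a graded free $A_*$-module $F$, with an $A_*$-linear differential $\partial$ of degree $-1$, that has the following properties:
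\begin{enumerate}
\item $F$ has a homogeneous basis whose degrees are the dimensions of the cells of $X$, counted with multiplicity, and $\partial F\subset(x,y)F$.
\item For every sparse $A$-module $N$, there is an isomorphism of graded $\F_p[x]$-modules
\[
N_*X\cong H_*(F\otimes_{A_*}N_*).
\]
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $M\in\cD(A_*)$ has homology in a single residue class modulo $q$. The module $H_*M$ has a free resolution of length at most $2$. Mapping this resolution into $M$ one step at a time shows that $M\cong H_*M$.

Now take two such objects with the same residue class. Since $q\ge4$, the terms $\Ext^1$ and $\Ext^2$ of the universal coefficient spectral sequence neither contribute to morphisms between them nor receive a differential from $\Hom$. Thus morphisms between them are the same as homomorphisms of their homology modules. It follows that, for sparse $N$, there are isomorphisms $\Phi(\Sigma^{-j}N)\cong\Sigma^{-j}N_*$ that are natural in $N$. Hence
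\[
N_jX=[A\wedge X^\vee,\Sigma^{-j}N]_A\cong\Hom_{\cD(A_*)}\big(\Phi(A\wedge X^\vee),\Sigma^{-j}N_*\big).
\]
By naturality, these isomorphisms commute with multiplication by $x$.

The homology $A_*(X^\vee)$ of $\Phi(A\wedge X^\vee)$ is finitely generated over the polynomial ring $A_*$. This object therefore has a minimal semifree model $G$ of finite rank. Put $F=\Hom_{A_*}(G,A_*)$. Then (2) holds, and $\partial F\subset(x,y)F$ by minimality. Taking $N=H\F_p$ gives $F\otimes_{A_*}\F_p\cong H_*(X;\F_p)$, which proves (1).
\end{proof}

Let $\cO$ be a discrete valuation ring with uniformizer $x$, equipped with a map of $\F_p[x]$-algebras $A_*\to\cO$ that sends $y$ into $x\cO$. Forget the grading on $F$. By the theory of elementary divisors, $F\otimes\cO$ is a direct sum of differential modules of the forms $\cO\xrightarrow{x^{e}}\cO$, with $e\ge1$, and $\cO$ with zero differential. Thus
\begin{equation}\label{eq:smith}
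H(F\otimes\cO)\cong\cO^{w}\oplus\bigoplus_{i=1}^{b}\cO/x^{e_i},\qquad c(X)=w+2b.
\end{equation}
We call $e_1,\dots,e_b$ the \emph{exponents} of $\partial$ over $\cO$. Two choices of $\cO$ will be used:
\[
\cO_0=\F_p[x]_{(x)},\quad y\mapsto0,\qquad\text{and}\qquad\cO_1=\F_p[x,z]_{(x)},\quad y\mapsto xz.
\]
The first is the $v_m$-axis, and the second is a generic line through the origin. Proposition~\ref{prop:model} for $N=k(m)$ shows that the exponents over $\cO_0$ describe connective Morava $K$-theory. Up to shifts of the summands,
\begin{equation}\label{eq:km}
k(m)_*X\cong\F_p[x]^{w_m(X)}\oplus\bigoplus_{i=1}^{b}\F_p[x]/x^{e_i}.
\end{equation}

\subsection{Moving the generic line to the axis}
The goal of this subsection is to show that the exponents over $\cO_0$ and $\cO_1$ coincide. We begin with the underlying fact about formal groups. Let $\Gamma=\pi_*(MU\wedge MU)$, with left and right units $\eta_L$ and $\eta_R$.

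\begin{lem}\label{lem:V}
There are an ideal $\fj\subset\Gamma$, generated by a regular sequence of homogeneous elements, and an element $z$ of degree $|y|-|x|$ in $V=\Gamma/\fj$, such that the following hold in $V$:
\begin{enumerate}
\item $p=0$, and $\eta_L(a_i)=0$ for $i\ne p^m-1$.
\item $\eta_R(a_i)=0$ for $i\ne p^m-1,p^k-1$.
\item $\eta_R(x)=\eta_L(x)$. Denoting this element by $x$, we have $\eta_R(y)=xz$.
\item $V$ is a free module over the polynomial ring $\F_p[x,z]$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\Gamma=MU_*[b_1,b_2,\dots]$. If $i+1$ is not a power of $p$, then $\eta_R(a_i)-\eta_L(a_i)$ is a unit multiple of $b_i$ modulo decomposables. The elements $\eta_L(a_i)$ and $\eta_R(a_i)$, for these $i$, are therefore part of a system of polynomial generators. The quotient by them classifies strict isomorphisms of $p$-typical laws, so it is $BP_*BP$. Killing in addition $p$ and the $\eta_L(v_j)$ with $j\ne m$ leaves
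\[
W=\F_p[x,t_1,t_2,\dots].
\]

Let $u_j\in W$ be the image of $\eta_R(v_j)$, and let $+_G$ denote the formal group law over $W$ given by $\eta_L$. With $t_0=1$, the formula for the right unit \cite[A2.2.5]{Rav86} reads
\[
{\sum_{i\ge0,\,j\ge1}}^{\!\!\!G}\ t_iu_j^{p^i}={\sum_{j\ge0}}^{G}\,x\,t_j^{p^m}.
\]
Modulo $x$, the law $G$ is additive and the right side vanishes. Induction on the degree shows that $x$ divides every $u_j$. All terms in the formula are now divisible by $x$, so modulo $x^2$ the formal sums are ordinary sums. Moreover, the terms on the left with $i\ge1$ vanish modulo $x^2$. Comparing degrees gives
\[
u_j=0\ \ (j<m),\qquad u_m=x,\qquad u_{m+j}=xz_{m+j}\ \ (j\geq1),
\]
where $z_{m+j}\equiv t_j^{p^m}$ modulo $x$.

Consequently, $x,z_{m+1},z_{m+2},\dots$ is a regular sequence in $W$. The ring $W$ is free over $\F_p[x,z_{m+1},z_{m+2},\dots]$ on the monomials in the $t_j$ whose exponents are all less than $p^m$. Take $V=W/(z_j:j>m,\ j\ne k)$ and $z=z_k$.
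\end{proof}

The $MU$-modules carried by the generic line are realized as follows. Define an $A$-module $B$ by the cofiber sequence
\[
\bigvee_{i\ge0}\Sigma^{|y|+i|z|}A\longrightarrow\bigvee_{i\ge0}\Sigma^{i|z|}A\longrightarrow B.
\]
On the $i$th summand, the first map is $x\iota_{i+1}-y\iota_i$, where the $\iota_i$ are the inclusions. It induces multiplication by $xz-y$ on $A_*[z]$. Hence $B$ is sparse and $B_*=\F_p[x,z]$, with $y$ acting as $xz$.

\begin{lem}\label{lem:T}
Let $\cB$ be a homogeneous basis of $V$ over $\F_p[x,z]$. There is an isomorphism of graded $\F_p[x]$-modules
\[
\bigoplus_{\beta\in\cB}\Sigma^{|\beta|}B_*X\ \cong\ \bigoplus_{\beta\in\cB}\bigoplus_{i\ge0}\Sigma^{|\beta|+i|z|}k(m)_*X.
\]
\end{lem}
\begin{proof}
Let $T$ be the quotient of $MU\wedge MU$ by the regular sequence of Lemma~\ref{lem:V}, so that $T_*=V$. By Lemma~\ref{lem:null}(1), the ideal $\fj$ acts on $T$ by null maps of $MU\wedge MU$-modules. We decompose $T$ with respect to each of its two $MU$-module structures.

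For the left structure, Lemma~\ref{lem:V}(1) and Lemma~\ref{lem:null}(2) provide maps $\Sigma^{|\beta|+i|z|}k(m)\to T$ that send $1$ to $z^i\beta$. These elements form a basis of $V$ over $\F_p[x]$, so we obtain an equivalence
\[
\bigvee_{\beta,i}\Sigma^{|\beta|+i|z|}k(m)\simeq T.
\]

For the right structure, Lemma~\ref{lem:V}(2) similarly provides maps $f_\beta\colon\Sigma^{|\beta|}A\to T$ that send $1$ to $\beta$. Lift $z$ to a homogeneous element $\tilde z\in\Gamma$. The maps $\tilde z^if_\beta$ define a map out of $\Sigma^{|\beta|}\bigvee_i\Sigma^{i|z|}A$. It extends to $\Sigma^{|\beta|}B$, because $\eta_R(x)\tilde z-\eta_R(y)$ belongs to $\fj$. On homotopy, the extension is the inclusion of $\F_p[x,z]\beta$ into $V$. This gives an equivalence
\[
\bigvee_\beta\Sigma^{|\beta|}B\simeq T.
\]

Smash both equivalences with $X$. The two actions of $x$ on $T_*X$ agree, since $\eta_L(x)-\eta_R(x)\in\fj$.
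\end{proof}

\begin{prop}\label{prop:invariance}
The exponents of $\partial$ over $\cO_0$ and over $\cO_1$ are the same, with the same multiplicities.
\end{prop}
\begin{proof}
For an $\F_p[x]$-module $H$ and an integer $e\ge0$, put $\mathrm{gr}^eH=x^eH/x^{e+1}H$. Let $P(t)$ and $P'(t)$ be the Poincar\'e series of $\mathrm{gr}^ek(m)_*X$ and $\mathrm{gr}^eB_*X$. The first is a Laurent polynomial. All modules in Lemma~\ref{lem:T} are bounded below and of finite type. We may therefore apply $\mathrm{gr}^e$, take Poincar\'e series, and cancel $\sum_\beta t^{|\beta|}$. The result is
\[
P'(t)=P(t)/(1-t^{|z|}).
\]

By Proposition~\ref{prop:model}, $B_*X\cong H_*(F\otimes\F_p[x,z])$. Thus $P'$ is the Poincar\'e series of the finitely generated graded $\F_p[z]$-module $\mathrm{gr}^eH_*(F\otimes\F_p[x,z])$. The displayed equality shows that this module has rank $P(1)$. Localizing at $(x)$, we find
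\[
\dim_{\F_p(z)}\mathrm{gr}^eH(F\otimes\cO_1)=\dim_{\F_p}\mathrm{gr}^eH(F\otimes\cO_0).
\]
In the notation of \eqref{eq:smith}, each side is $w+\#\{i:e_i>e\}$ for the ring in question. These numbers, for all $e\ge0$, determine the exponents.
\end{proof}

\subsection{Short differentials}
Along the generic line, the grading bounds the exponents.

\begin{prop}\label{prop:short}
Let $D$ be the width of $X$, and let $E=\lfloor(D-1)/|y|\rfloor$. At least $\frac12(c(X)-w_k(X))$ of the exponents in \eqref{eq:km} are at most $E$.
\end{prop}
\begin{proof}
Put $r=\frac12(c(X)-w_k(X))$. We may assume that $r>0$. By Proposition~\ref{prop:model} for $N=K(k)$, the matrix $\partial$ has rank $r$ modulo $x$. Choose an $r\times r$ submatrix $M$ whose determinant is not divisible by $x$.

Let $\nu$ be the valuation of $\cO_1$. The substitution $y=xz$ sends distinct monomials to distinct monomials. For a nonzero polynomial $f\in A_*$, the value $\nu(f)$ is therefore the least $i+j$ such that $x^iy^j$ occurs in $f$. If $f$ is homogeneous, then $|x|<|y|$ implies
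\[
\nu(f)\ge|f|/|y|,
\]
with equality when $f$ is not divisible by $x$.

The entry of $\partial$ from a basis element of degree $d'$ to one of degree $d$ is homogeneous of degree $d'-d-1\le D-1$. Thus $\det M$ is homogeneous, say of degree $\delta$, and $\nu(\det M)=\delta/|y|$. Every nonzero cofactor of $M$ is homogeneous of degree at least $\delta-(D-1)$. By Cramer's rule, the entries of $M^{-1}$ have valuation at least $-(D-1)/|y|$. Valuations are integers, so $x^EM^{-1}$ has entries in $\cO_1$. It follows that there are matrices $U$ and $U'$ over $\cO_1$ with
\[
U\,\partial\,U'=x^E\cdot 1_r,
\]
where $1_r$ is the identity matrix of size $r$.

Let $r'$ be the number of exponents over $\cO_1$ that are at most $E$. Using the Smith normal form, write $\partial=\partial'+x^{E+1}\partial''$ over $\cO_1$, with $\partial'$ of rank $r'$. Then
\[
U\partial'U'=x^E(1_r-x\,U\partial''U')
\]
has rank $r$. Hence $r'\ge r$, and Proposition~\ref{prop:invariance} finishes the proof.
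\end{proof}

\section{Separation of scales}

We now convert Proposition~\ref{prop:short} into a statement about cells. We apply it first in the limit over primes and then at each fixed prime.

\subsection{The separation inequality}

\begin{thm}\label{thm:sep}
Let $J\ge1$, and let $X$ be a nonzero finite spectrum of width $D$. Let $X_1,\dots,X_Q$ be the pieces obtained by cutting $X$ at any set of gaps of length at least $D/p^J$. Then
\[
\sum_{i=1}^Qw_m(X_i)\le w_{m+J}(X)\qquad\text{for all }m\ge0.
\]
In particular, if $X$ has type at least $n\ge J$, then every $X_i$ has type at least $n-J$.
\end{thm}
\begin{proof}
Put $k=m+J$. If $D\le2p^k-2$, then $w_k(X)=c(X)=\sum_ic(X_i)$ by \eqref{eq:collapse}, and the claim is clear. Assume from now on that $D\ge2p^k-1$.

Suppose that $m=0$. The chosen gaps have length greater than $1$, so the connecting maps in rational homology vanish. Therefore $\sum_iw_0(X_i)=w_0(X)\le w_k(X)$.

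Suppose that $m\ge1$, and use the notation of the previous section. Our assumption on $D$ gives $E\ge1$. Since $|y|=2p^{m+J}-2\ge p^J(2p^m-1)$, the length $g$ of any chosen gap satisfies
\begin{equation}\label{eq:gap}
E|x|+1\le E(2p^m-1)\le\frac{E|y|}{p^J}<\frac D{p^J}\le g.
\end{equation}

For a finite spectrum $Y$ and $e\ge1$, let
\[
h_e(Y)=\dim_{\F_p}(k(m)/x^e)_*Y.
\]
If $e\le E+1$, then the homotopy of $k(m)/x^e$ lies in degrees between $0$ and $E|x|$. Consider a chosen gap $(d,d+g)$. The $k(m)/x^e$-homology of a complex with cells of dimension at most $d$ lies in degrees at most $d+E|x|$. That of a complex with cells of dimension at least $d+g$ lies in degrees at least $d+g$. By \eqref{eq:gap}, the connecting map between two such complexes is zero. Hence
\[
h_e(X)=\sum_ih_e(X_i)\qquad\text{for }e=E,\ E+1.
\]

On the other hand, if $e_1,\dots,e_b$ are the exponents of $Y$ in \eqref{eq:km}, then
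\[
h_e(Y)=e\,w_m(Y)+2\sum_j\min(e_j,e).
\]
Since $c(Y)=w_m(Y)+2b$, this gives
\[
h_{E+1}(Y)-h_E(Y)=w_m(Y)+2\,\#\{j:e_j>E\}=c(Y)-2\,\#\{j:e_j\le E\}.
\]
The middle expression is at least $w_m(Y)$. For $Y=X$, the last expression is at most $w_k(X)$ by Proposition~\ref{prop:short}. We conclude that
\[
\sum_iw_m(X_i)\le\sum_i\big(h_{E+1}(X_i)-h_E(X_i)\big)=h_{E+1}(X)-h_E(X)\le w_k(X).\qedhere
\]
\end{proof}

\subsection{The generic prime}
Let $\cF$ be a non-principal ultrafilter on the set of odd primes. The ultrapower $\Z^{\cF}$ is an ordered ring in which the class $[p]$ exceeds every integer. For nonnegative $a,b\in\Z^{\cF}$, write $a\ll b$ if $ja<b$ for all $j\in\N$.

A \emph{bounded family} is a collection $X=(X_p)$ of nonzero finite $p$-local spectra such that $c(X_p)$ is bounded. Such a family defines a compact object in the protoproduct $\prod^{\flat}_{\cF}\Sp_{(p)}$ of \cite[Section 3]{BSS}. Each of the bounded quantities $c(X_p)$, $w_m(X_p)$, and the number of gaps of $X_p$ is constant on a set in $\cF$. We define the corresponding invariant of $X$ to be this constant value. The width $D$ of $X$ and the lengths of its gaps are elements of $\Z^{\cF}$.

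\begin{defn}
A gap of length $g$ is \emph{large} unless $g\ll D$. The \emph{layers} of $X$ are the bounded families obtained by cutting at all large gaps.
\end{defn}

\begin{thm}\label{thm:limit}
Let $X$ be a bounded family of type at least $n\ge1$. Then $X$ has at least two layers, and each of them has type at least $n-1$ and width $\ll D$. Consequently, $c(X)\ge2^n$.
\end{thm}
\begin{proof}
A wedge of spheres is not rationally acyclic, so $D>0$. A finite sum of elements that are $\ll D$ is again $\ll D$. Hence some gap is large, and every layer has width $\ll D$.

If a gap of length $g$ is large, then $jg\ge D$ for some $j\in\N$, and so $[p]\,g\ge D$. Thus Theorem~\ref{thm:sep} applies to $X_p$ with $J=1$ for all $p$ in some set of $\cF$. It shows that the layers have type at least $n-1$. The last claim follows by induction on $n$.
\end{proof}

\begin{cor}
Fix $n\ge1$, an integer $N$, and $\varepsilon>0$. For all but finitely many $p$, every nonzero finite $p$-local spectrum of type at least $n$ with at most $N$ cells has at least $2^n$ cells. Moreover, if its width is $D$, it can be cut into two or more pieces of type at least $n-1$ and width less than $\varepsilon D$.
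\end{cor}
\begin{proof}
Otherwise, choose a counterexample at each of infinitely many primes, and choose $\cF$ to contain this set of primes. Theorem~\ref{thm:limit} and {\L}o\'s's theorem give a contradiction.
\end{proof}

\subsection{The proof of the main result}
At a fixed prime there may be no gap of length $D/p$ or more. In that case there are many smaller gaps, and the extra pieces compensate for a larger drop in type.

\begin{lem}\label{lem:count}
Let $X$ be a finite spectrum of width $D>0$. For $J\ge1$, let $Q_J$ be the number of pieces obtained by cutting at all gaps of length at least $D/p^J$.
\begin{enumerate}
\item If $p\ge5$, then either $Q_1\ge2$, or $Q_J>2^J$ for some $J\ge2$.
\item If $p=3$, then $Q_J\ge(3/2)^J$ for some $J\ge1$.
\end{enumerate}
\end{lem}
\begin{proof}
For a gap of length $g$, let $J_0\ge1$ be minimal with $g\ge D/p^{J_0}$. Then
\[
\frac gD\le p^{1-J_0}=(p-1)\sum_{J\ge J_0}p^{-J}.
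\]
The lengths of the gaps add up to $D$, so summing over all gaps yields
\[
1\le(p-1)\sum_{J\ge1}(Q_J-1)\,p^{-J}.
\]
If the conclusion of (1) fails, then the right side is at most
\[
(p-1)\sum_{J\ge2}(2^J-1)\,p^{-J}=\frac{3p-2}{p(p-2)},
\]
which is less than $1$ for $p\ge5$. If the conclusion of (2) fails, then the right side is less than $2\sum_{J\ge1}(2^{-J}-3^{-J})=1$.
\end{proof}

\begin{thm}\label{thm:main}
Put $\theta=2$ if $p\ge5$ and $\theta=3/2$ if $p=3$. If $X$ is a nonzero finite spectrum of type at least $n$, then $H_i(X;\F_p)\ne0$ for at least $\theta^n$ values of $i$.
\end{thm}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. If $n\ge1$, then $X$ is not a wedge of spheres, so it has positive width $D$. By Lemma~\ref{lem:count}, there is a $J\ge1$ with $Q_J\ge\theta^J$. Cut $X$ at all gaps of length at least $D/p^J$. The pieces have homology in disjoint nonempty sets of degrees, so we are done if $J\ge n$.

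If $J<n$, then every piece has type at least $n-J$ by Theorem~\ref{thm:sep}. By induction, each piece has homology in at least $\theta^{n-J}$ degrees. This gives at least $Q_J\,\theta^{n-J}\ge\theta^n$ degrees in total.
\end{proof}

The generalized Moore spectra of \cite{HS} have type $n$ and $2^n$ cells, so the bound is sharp for $p\ge5$.

\section{Applications}

Throughout this section we assume that $p\ge5$.

\subsection{The Morava $K$-theories of a finite spectrum}
The main theorem used only the part of Theorem~\ref{thm:sep} in which the right side vanishes. The full inequality gives a statement about spectra of every type.

\begin{thm}
Every nonzero finite spectrum $X$ satisfies $\sum_{m\ge0}2^{-m-1}w_m(X)\ge1$.
\end{thm}
\begin{proof}
Denote the sum by $\Psi(X)$, and use induction on $c(X)$. If $X$ has width zero, then it is a wedge of spheres and $\Psi(X)=c(X)\ge1$.

Otherwise, choose $J\ge1$ with $Q_J\ge2^J$ by Lemma~\ref{lem:count}. The corresponding pieces $X_i$ have fewer cells than $X$. The inductive hypothesis and Theorem~\ref{thm:sep} give
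\[
2^J\le\sum_i\Psi(X_i)\le\sum_{m\ge0}2^{-m-1}w_{m+J}(X)\le2^J\Psi(X).\qedhere
\]
\end{proof}

\begin{cor}
Let $n\ge1$, and let $f\colon X\to Y$ be a map of finite spectra with $c(X)+c(Y)<2^n$. If $K(n-1)_*f$ is an isomorphism, then $f$ is an equivalence.
\end{cor}
\begin{proof}
The cofiber has type at least $n$ by Ravenel's inequality, and it has fewer than $2^n$ cells. It is zero by Theorem~\ref{thm:main}.
\end{proof}

\subsection{Complexes with the least number of cells}

\begin{thm}
Let $X$ be a nonzero finite spectrum of type at least $n$. The following are equivalent:
\begin{enumerate}
\item $c(X)=2^n$.
\item $BP_*X$ is a shift of $BP_*/(x_0,\dots,x_{n-1})$ for a regular sequence of homogeneous elements $x_i$.
\end{enumerate}
\end{thm}
\begin{proof}
Assume (2). The Koszul complex shows that $\Tor^{BP_*}(BP_*X,\F_p)$ has dimension $2^n$. The universal coefficient spectral sequence then gives $c(X)\le2^n$, and Theorem~\ref{thm:main} gives equality.

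We prove the converse by induction on $n$. If $n=0$, then $X$ is a sphere, so let $n\ge1$. Suppose that $Q_J>2^J$ for some $J$. The count in the proof of Theorem~\ref{thm:main} would then give $c(X)>2^n$. By Lemma~\ref{lem:count}(1), $X$ must therefore have a gap of length at least $D/p$. Cutting at this gap produces a cofiber sequence
\[
\Sigma^{-1}X_2\xrightarrow{\ f\ }X_1\longrightarrow X,
\]
in which $X_1$ and $X_2$ have type at least $n-1$. By Theorem~\ref{thm:main}, each has exactly $2^{n-1}$ cells. By induction, their $BP$-homologies are shifts of $BP_*/\fa$ and $BP_*/\fb$, respectively, where $\fa$ and $\fb$ are generated by regular sequences of length $n-1$.

Recall that if $Y$ has type at least $j$, then $BP_*Y$ is $v_i$-power torsion for every $i<j$ \cite[Theorem 2.1]{Rav84}. Thus the radicals of $\fa$ and $\fb$ contain the prime ideal $I_{n-1}$, which has height $n-1$. Both ideals are extended from a polynomial subring on finitely many variables, where complete intersections are unmixed. Hence they are $I_{n-1}$-primary. In particular, $v_{n-1}$ acts injectively on $BP_*/\fa$ and on $BP_*/\fb$.

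The kernel and cokernel of $BP_*f$ are subquotients of shifts of $BP_*X$, so they are $v_{n-1}$-power torsion. It follows that $BP_*f$ is injective and becomes an isomorphism after inverting $v_{n-1}$. Comparing annihilators gives $\fa=\fb$. The map $BP_*f$ is therefore multiplication by a homogeneous non-zero-divisor $x_{n-1}$ on $BP_*/\fa$, and $BP_*X$ is a shift of $BP_*/(\fa,x_{n-1})$.
\end{proof}

\begin{rem}
Two questions remain open. The first is whether the bound $2^n$ holds at the primes $2$ and $3$. The second is whether a complex of type exactly $n$ must satisfy $w_n(X)\ge2^n$. This would be a $K(n)$-local form of the bound on cells. Our argument does not reach it, because the skeletal filtration is not an invariant of the $K(n)$-localization.
\end{rem}

\begin{thebibliography}{Ang26}

\bibitem[AM71]{AM}
J.~F. Adams and H.~R. Margolis, \emph{Modules over the Steenrod algebra}, Topology \textbf{10} (1971), 271--282.

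\bibitem[Ang08]{Ang08}
V.~Angeltveit, \emph{Topological Hochschild homology and cohomology of $A_\infty$ ring spectra}, Geom. Topol. \textbf{12} (2008), 987--1032.

\bibitem[Ang26]{Ang26}
V.~Angeltveit, \emph{The Smith--Toda complex $V(4)$ exists for $p\ge11$}, arXiv:2610.23215.

\bibitem[ABI07]{ABI}
L.~L. Avramov, R.-O. Buchweitz, and S.~Iyengar, \emph{Class and rank of differential modules}, Invent. Math. \textbf{169} (2007), 1--35.

\bibitem[BSS20]{BSS}
T.~Barthel, T.~M. Schlank, and N.~Stapleton, \emph{Chromatic homotopy theory is asymptotically algebraic}, Invent. Math. \textbf{220} (2020), 737--845.

\bibitem[BE77]{BE}
D.~A. Buchsbaum and D.~Eisenbud, \emph{Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension $3$}, Amer. J. Math. \textbf{99} (1977), 447--485.

\bibitem[Car86]{Car}
G.~Carlsson, \emph{Free $(\Z/2)^k$-actions and a problem in commutative algebra}, Transformation groups, Pozna\'n 1985, Lecture Notes in Math., vol.~1217, Springer, 1986, pp.~79--83.

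\bibitem[Fra96]{Fra}
J.~Franke, \emph{Uniqueness theorems for certain triangulated categories possessing an Adams spectral sequence}, preprint, 1996.

\bibitem[Hal85]{Hal}
S.~Halperin, \emph{Rational homotopy and torus actions}, Aspects of topology, London Math. Soc. Lecture Note Ser., vol.~93, Cambridge Univ. Press, 1985, pp.~293--306.

\bibitem[HS98]{HS}
M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy theory. II}, Ann. of Math. (2) \textbf{148} (1998), 1--49.

\bibitem[IW18]{IW}
S.~B. Iyengar and M.~E. Walker, \emph{Examples of finite free complexes of small rank and small homology}, Acta Math. \textbf{221} (2018), 143--158.

\bibitem[JW75]{JW}
D.~C. Johnson and W.~S. Wilson, \emph{$BP$ operations and Morava's extraordinary $K$-theories}, Math. Z. \textbf{144} (1975), 55--75.

\bibitem[Mit85]{Mit}
S.~A. Mitchell, \emph{Finite complexes with $A(n)$-free cohomology}, Topology \textbf{24} (1985), 227--246.

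\bibitem[Ope26]{OAI}
OpenAI, \emph{Finite Smith--Toda complexes at varying primes}, preprint, 2026, \url{github.com/openai/math}.

\bibitem[Pat12]{Pat}
I.~Patchkoria, \emph{On the algebraic classification of module spectra}, Algebr. Geom. Topol. \textbf{12} (2012), 2329--2388.

\bibitem[PP21]{PP}
I.~Patchkoria and P.~Pstr\k{a}gowski, \emph{Adams spectral sequences and Franke's algebraicity conjecture}, arXiv:2110.03669.

\bibitem[Rav84]{Rav84}
D.~C. Ravenel, \emph{Localization with respect to certain periodic homology theories}, Amer. J. Math. \textbf{106} (1984), 351--414.

\bibitem[Rav86]{Rav86}
D.~C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Pure and Applied Mathematics, vol.~121, Academic Press, 1986.

\bibitem[Str99]{Str}
N.~P. Strickland, \emph{Products on $MU$-modules}, Trans. Amer. Math. Soc. \textbf{351} (1999), 2569--2606.

\bibitem[Wal17]{Wal}
M.~E. Walker, \emph{Total Betti numbers of modules of finite projective dimension}, Ann. of Math. (2) \textbf{186} (2017), 641--646.

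\end{thebibliography}

\end{document}
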